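\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\def\rr{\mathbb{R}}
\def\p{\partial}
\def\<{\langle}
\def\>{\rangle}
\def\div{{\rm div}}
\def\HH{\mathcal{H}}
\def\NN{\mathcal{N}}
\def\MM{\mathcal{M}}
\def\mm{\mathbf{m}}
\def\ep{\epsilon}

\begin{document}

\title{Least-area partitions of a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the least-area way of dividing the unit ball of $\rr^{n+1}$ into $q\le n+2$ regions of prescribed volumes. For all volumes the minimizer is unique up to isometry, and it is a conformal image of the partition by cones over a regular simplex. This extends the theorem of Ca\~nete and Ritor\'e on three regions in a disk to every dimension. We also prove that a stable partition of the ball into at most $n+2$ regions has spherical interfaces. Both results come from a Minkowski-type test function with values in a Clifford module.
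\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A classical theorem of Burago--Maz'ya \cite{BM} and Bokowski--Sperner \cite{BS} says that the hypersurface of least area cutting a Euclidean ball into two given volumes is a flat disk or a spherical cap orthogonal to the boundary. Stability alone forces the same conclusion. After the work of Ros--Vergasta \cite{RV} and Nunes \cite{Nu} on surfaces, this was shown in all dimensions by Wang--Xia.

\begin{theorem}[\cite{WX}]
A compact immersed stable hypersurface with constant mean curvature and free boundary in a Euclidean ball is a flat disk or a spherical cap.
\end{theorem}

The proof tests stability with functions read off from a Minkowski-type formula. Guo--Li--Xia \cite{GLX} developed this method for higher order mean curvatures in a half-space and in a horoball. They work with angle-preserving variations, for which the second variation has no boundary term, and they obtain such a variation from a Minkowski-type formula. In this paper we use a related test function for a problem in which the hypersurface branches.

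Let $B$ be the open unit ball of $\rr^{n+1}$. A \emph{partition} $\Omega=(\Omega_1,\dots,\Omega_q)$ consists of disjoint sets of finite perimeter and positive volume which cover $B$ up to a null set. These sets, called \emph{cells}, need not be connected. We put
\[
V(\Omega)=(|\Omega_1|,\dots,|\Omega_q|),\qquad A(\Omega)=\frac12\sum_i P(\Omega_i;B).
\]
The partition problem asks for the minimizers of $A$ when $V$ is prescribed.

There is a natural candidate when $q\le n+2$. Let $c_1,\dots,c_q\in\rr^{n+1}$ be the vertices of a regular simplex. The \emph{simplex partition} has the cells $\{x\in B:\<c_i,x\><\<c_j,x\>\text{ for }j\ne i\}$. A \emph{standard partition} is its image under a conformal diffeomorphism of $B$. The first case with more than two cells was solved by Ca\~nete--Ritor\'e.

\begin{theorem}[\cite{CR}]
The least-perimeter partition of a disk into three regions of given areas is standard.
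\end{theorem}

Without the container, the analogous question is Sullivan's multi-bubble conjecture \cite{SM}. Hutchings--Morgan--Ritor\'e--Ros \cite{HMRR} proved it for double bubbles in $\rr^3$, and Milman--Neeman \cite{MN1,MN2} treated up to five bubbles in sufficiently high dimension. Z.~Wang \cite{Wa} recently proved it in Euclidean space and in the sphere except for the largest number of bubbles, and that case is the subject of \cite{C1,C2,C3}. Reflection transfers such results to a half-space or a hemisphere. It does not transfer them to $B$, since inversion is not an isometry. As far as we know, the problem in $B$ has been open whenever $n\ge2$ and $q\ge3$, even for three equal volumes in $\rr^3$.

Our first result solves it in the whole range in which standard partitions exist.

\begin{theorem}\label{main}
Let $n\ge2$ and $2\le q\le n+2$, and let $v_1,\dots,v_q$ be positive numbers with sum $|B|$. Up to an orthogonal transformation there is exactly one standard partition with these volumes. Up to null sets and orthogonal transformations, it is the unique minimizer of $A$ among partitions with these volumes.
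\end{theorem}

\begin{corollary}
For $q\le n+2$ equal volumes the simplex partition is the unique minimizer. In particular, dividing the unit ball of $\rr^3$ into three equal volumes takes area at least $3\pi/2$, and dividing it into four takes area at least $3\arccos(-1/3)$.
\end{corollary}

Our second result concerns stable partitions, which are defined in Section \ref{sec3}. No symmetry is assumed.

\begin{theorem}\label{stable}
Let $n\ge2$ and $2\le q\le n+2$. In a stable partition of $B$ with $q$ cells, each component of each interface lies in a sphere or a hyperplane.
\end{theorem}

Both proofs rest on one test function. Attach anticommuting complex structures $\gamma_1,\dots,\gamma_q$ on some $\rr^d$ to the cells, and put $\gamma=(\gamma_i-\gamma_j)/\sqrt2$ on the interface between $\Omega_i$ and $\Omega_j$. For an affine map $g=\<a,x\>+b$ into $\rr^d$, let
\[
f=\gamma g+\<a,\nu\>+\<x,\nu\>b .
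\]
This is a Clifford-valued relative of the test function $\alpha(1-\cos\theta\<E_{n+1},\nu\>)-H_{r+1}\<x,\nu\>$ of \cite{GLX}. Its last two terms come from a conformal field, so they preserve the angles at the triple junctions. Its first term has the same length on all interfaces, so its junction terms cancel. Using the Minkowski-type formula of \cite{WX}, we find that the second variations of the components of $f$ add up to
\begin{equation}\label{square}
-\int_\Sigma|\mathring h|^2|g|^2-n\int_\Sigma|\<a,\nu\>-kg+\gamma b|^2 ,
\end{equation}
where $k$ is the normalized mean curvature. There are $d(n+2)$ parameters and only $d(q-1)$ volume constraints, and Theorem \ref{stable} follows. For Theorem \ref{main} we apply \eqref{square} to minimizers of penalized problems. This gives a strong maximum principle on the set of minimizers, which only the standard partitions can satisfy.

Several other ingredients are borrowed. Fields of the form $(z_i-z_j)g$, the cancellation of their junction terms on summing over $z$, and the vector $\nu-kx$ are due to Milman--Neeman \cite{MN1}, who secure the volume constraints by a reflection symmetry. Passing to penalized minimizers follows the selection principle of Cicalese--Leonardi \cite{CL}, and the barrier in Section \ref{sec5} is that of Hopf and Bony \cite{Bo}. We use no result of \cite{Wa,C1,C2,C3}. We have not compared their methods with ours in detail, and we claim no priority for a version of \eqref{square} without boundary.

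The paper is arranged as follows. Section \ref{sec2} contains algebraic preliminaries and describes the standard partitions. Section \ref{sec3} sets up the variational formulas and defines stability. In Section \ref{sec4} we derive \eqref{square} and prove Theorem \ref{stable}. In Section \ref{sec5} we prove Theorem \ref{main}. The appendix reduces the regularity we need to known interior results.

\section{Preliminaries}\label{sec2}

Let $E=\{y\in\rr^q:\sum y_i=0\}$ and $e_{ij}=e_i-e_j$. Put $d=2^q$, and let $\gamma_i=e_i\wedge{}-\iota_{e_i}$ act on $\Lambda\rr^q\cong\rr^d$. These matrices are skew-symmetric and satisfy $\gamma_i\gamma_j+\gamma_j\gamma_i=-2\delta_{ij}$. For $y\in E$ set $\gamma(y)=2^{-1/2}\sum y_i\gamma_i$. Then
\begin{equation}\label{cliff}
(t+\gamma(y))(t-\gamma(y))=t^2+\tfrac12|y|^2\qquad(t\in\rr).
\end{equation}
Hence $t\pm\gamma(y)$ is invertible for $y\ne0$, and $\gamma(e_{ij})$ is skew-symmetric and orthogonal.

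From now on hyperplanes count as spheres. We identify $\ell=(c,k,\zeta)\in\rr^{n+3}$ with the function
\[
\ell(x)=\<c,x\>+\frac k2(1+|x|^2)-\zeta .
\]
Oriented spheres are the zero sets of the elements of the quadric
\[
\mathcal S=\{|c|^2-k^2+2k\zeta=1\}.
\]
Such a sphere has unit normal $\nu=c+kx$ and principal curvatures $k$. Along it we have, with $u=\<x,\nu\>$,
\begin{equation}\label{czeta}
c=\nu-kx,\qquad \zeta=u+\frac k2(1-|x|^2).
\end{equation}
A tangent vector $\dot\ell$ to $\mathcal S$ moves the sphere with normal speed $-\dot\ell(x)$. If this speed vanishes on an open piece of the sphere, then $\dot\ell$ is a multiple of $\ell$, and so $\dot\ell=0$.

For $k\in E$ let $G_k=\frac12I+k\otimes k$, an operator on $E$. Since $q-1\le n+1$, there is a linear map $C:E\to\rr^{n+1}$ with $C^TC=G_k$, and it is unique up to $O(n+1)$. Write $Cy=\sum y_ic_i$ with $\sum c_i=0$, and let $\ell_i=(c_i,k_i,0)$. We denote by $\Omega(C,k)$ the partition with cells $\{x\in B:\ell_i(x)<\ell_j(x)\text{ for }j\ne i\}$.

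\begin{lemma}\label{std}
The standard partitions are exactly the partitions $\Omega(C,k)$. In each of them, any two cells share an interface which reaches $\p B$. Two standard partitions with the same volumes differ by an orthogonal transformation.
\end{lemma}

\begin{proof}
The map $x\mapsto(2x,1+|x|^2)/(1-|x|^2)$ identifies $B$ with the hyperboloid, and $2\ell_i/(1-|x|^2)$ with the linear function whose coefficients are $(c_i,k_i)$. The condition $C^TC=G_k$ says that these points form a centered regular simplex with unit edges in Minkowski space. The conformal group of $B$ acts as the orthochronous Lorentz group, which is transitive on such simplices. This proves the first claim. The second holds for the simplex partition, and hence for its conformal images.

For the third, let $0\ne z\in E$ and move $k$ with velocity $z$. Put $\xi=C(C^TC)^{-1}k$ and solve $\dot c_i=z_i\xi$. Since $C^T\xi=k$, the relation $C^TC=G_k$ is preserved. Moreover $|\xi|^2=2|k|^2/(1+2|k|^2)<1$. Thus $\dot\ell_i=z_i\hat g$, where $\hat g=\<\xi,x\>+\frac12(1+|x|^2)>0$. Denoting the interfaces by $\Sigma_{ij}$, we get
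\[
\frac d{dt}\<z,V\>=-\sum_{i<j}\int_{\Sigma_{ij}}(z_i-z_j)^2\hat g<0 .
\]
So $V$ is an injective function of $k$.
\end{proof}

\section{Free boundary partitions and stability}\label{sec3}

Let $\Sigma_{ij}=B\cap\p^*\Omega_i\cap\p^*\Omega_j$, and let $\Sigma$ be the closure of the union of these interfaces. Let $\nu_{ij}$ be the unit normal pointing from $\Omega_i$ into $\Omega_j$. The graph of nonempty interfaces is connected because $B$ is connected.

\begin{definition}\label{reg}
A partition is \emph{regular} if its cells are open with union $B\setminus\Sigma$, if $\HH^n(\Sigma\cap B_s(x))\le Cs^n$ for all balls, and if the following holds. There is a compact set $S$, which is a countable union of compact sets of finite $\HH^{n-2}$ measure, such that near each point of $\Sigma\setminus S$ the set $\Sigma$ is one of the following:
\begin{itemize}
\item[(a)] a smooth hypersurface in $B$ separating two cells;
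\item[(b)] three smooth hypersurfaces in $B$ meeting transversally along a common boundary and separating three cells;
\item[(c)] a smooth hypersurface separating two cells and meeting $\p B$ transversally along its boundary.
\end{itemize}
\end{definition}

We write $\Gamma$ for the triple junctions in (b), and $\p\Sigma$ for the boundary points in (c). Let $\mu$ be the outer conormal of an interface, $h=d\nu$ its second fundamental form, and $\mathring h$ the traceless part of $h$. The symbols $\int_\Sigma$, $\int_\Gamma$ and $\int_{\p\Sigma}$ include summation over the interfaces $\Sigma_{ij}$ with $i<j$.

The set $S$ has zero capacity. Precisely, there are smooth functions $0\le\eta\le1$ which vanish near $S$, equal $1$ outside an arbitrarily small neighborhood of $S$, and have $\int_{\Sigma\cup\p B}|\nabla\eta|^2$ arbitrarily small. For a compact set of finite $\HH^{n-2}$ measure this is \cite[Section 4.7.2]{EG}, whose proof uses only the area bound. For $S$ we multiply finitely many such functions. We call them \emph{cutoffs}, and write $\eta\to1$ for a sequence of them whose neighborhoods shrink to $S$ and whose energies tend to zero.

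A \emph{field} is a family $f=(f_{ij})$ of functions on the interfaces with $f_{ji}=-f_{ij}$. For $z\in\rr^q$, the field $z_i-z_j$ is again denoted by $z$. Likewise $\gamma$ is the matrix-valued field $\gamma(e_{ij})$. A field is \emph{admissible} if it is smooth up to $\Gamma\cup\p\Sigma$, vanishes near $S$, and satisfies $f_{ij}+f_{jl}+f_{li}=0$ on $\Gamma$.

A smooth vector field on $\bar B$ is called \emph{tangent} if it is tangent to $\p B$. By a partition of unity, each admissible field equals $\<Y,\nu\>$ for a tangent $Y$ vanishing near $S$. The first variation $\delta V(f)\in E$ of the volumes is given by $\<z,\delta V(f)\>=\int_\Sigma zf$. Fields supported near points of type (a) realize every element of $E$.

We shall need nonconstant pressures $p_i=k_i+\pi_i$, where $k\in E$ and $\pi_i\in C^\infty(\bar B)$. Put
\[
\mathcal F=A-n\sum_i\int_{\Omega_i}p_i,\qquad \kappa=p_i-p_j\ \text{ on }\Sigma_{ij},\qquad \omega=\max_i\|\pi_i\|_{C^1}.
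\]
A partition is \emph{stationary} if $\delta\mathcal F(Y)=0$ for all tangent $Y$. If it is also regular, then ${\rm tr}\,h=n\kappa$, the three conormals on $\Gamma$ add up to zero, and $\mu=x$ on $\p\Sigma$. Applying the divergence theorem to $\eta Y$ and letting $\eta\to1$, we obtain
\begin{equation}\label{div}
\int_\Sigma\div_\Sigma Y=n\int_\Sigma\kappa\<Y,\nu\>+\int_{\p\Sigma}\<Y,x\>
\end{equation}
for every smooth $Y$. The case $Y=x$ shows first that $\p\Sigma$ has finite measure.

For tangent $X$ and $Y$, let $Q(X,Y)$ be the derivative of $\delta\mathcal F(X)$ along the flow of $Y$. At a stationary partition $Q$ is symmetric, because $\delta\mathcal F([X,Y])=0$, and $Q(Y,Y)$ is the second variation of $\mathcal F$. The following formula is standard. See \cite{HMRR,MN1} for the term on $\Gamma$ and \cite{RV} for the term on $\p\Sigma$; the term $\p_\nu\kappa$ comes from differentiating the pressures.

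\begin{prop}
Let $\Omega$ be regular and stationary. Let $X,Y$ be tangent with normal components $f',f$, and suppose that $Y$ vanishes near $S$. Then $Q(X,Y)$ equals
\begin{equation}\label{Q}
Q(f',f):=\int_\Sigma\big[\<\nabla f',\nabla f\>-(|h|^2+n\p_\nu\kappa)f'f\big]-\int_\Gamma\varrho f'f-\int_{\p\Sigma}f'f .
\end{equation}
Here $\varrho_{ij}=(h_{il}(\mu,\mu)+h_{jl}(\mu,\mu))/\sqrt3$ at a junction of the cells $i,j,l$. In particular,
\begin{equation}\label{rhosum}
\varrho_{ij}+\varrho_{jl}+\varrho_{li}=0 .
\end{equation}
\end{prop}

\begin{definition}
A partition is \emph{stable} if it is regular, is stationary with constant pressures, and satisfies $Q(Y,Y)\ge0$ for all tangent $Y$ with $\delta V=0$.
\end{definition}

A \emph{moment} is a functional $\sum_i\int_{\Omega_i}\varphi_i$ with $\varphi_i\in C^\infty(\bar B)$. Its first variation is $\int_\Sigma(\varphi_i-\varphi_j)f$. The next two statements are proved in Appendix \ref{app}.

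\begin{theorem}\label{regthm}
Let $\mm=(\sum_i\int_{\Omega_i}\varphi_{\alpha i})_\alpha$ be a finite family of moments, and let $\Psi$ be a smooth function. Suppose that $\Omega$ minimizes $A-\Psi(\mm)$ among partitions with the same volumes. Then, after a change on a null set, $\Omega$ is regular and stationary with $n\pi_i=\sum_\alpha\p_\alpha\Psi(\mm)\varphi_{\alpha i}$. Moreover,
\[
Q(Y,Y)\ge\nabla^2\Psi(\delta\mm,\delta\mm)\qquad\text{for all tangent $Y$ with $\delta V=0$.}
\]
In particular, minimizers of $A$ are stable.
\end{theorem}

\begin{prop}\label{conv}
Let $\Omega^m$ be stationary partitions with $\omega^m\to0$. Suppose that they converge in $L^1$ to a minimizer $\Omega$ of $A$, and that $A(\Omega^m)\to A(\Omega)$. Then:
\begin{itemize}
\item[(i)] the constants $k^m$ converge to the pressures $k$ of $\Omega$;
\item[(ii)] $\int_{\Sigma^m}F_{ij}(x,\nu)\to\int_\Sigma F_{ij}(x,\nu)$ for continuous $F_{ij}$ with $F_{ji}(x,-\nu)=F_{ij}(x,\nu)$;
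\item[(iii)] near each point of $\Sigma$ of type {\rm(a)} or {\rm(c)}, the set $\Sigma^m$ is eventually a single sheet between the same two cells, and it converges to $\Sigma$ in $C^1$.
\end{itemize}
\end{prop}

\section{Rigidity for stable partitions of a ball}\label{sec4}

\subsection{Key formulae for stationary partitions}

In this subsection $\Omega$ is regular and stationary, $\omega\le1$, and the number of cells is arbitrary. For $a\in\rr^{n+1}$ and $b\in\rr$ put $g=\<a,x\>+b$ and
\[
X=\<a,x\>x-\tfrac12(1+|x|^2)a,\qquad R=X+a+bx=gx+\tfrac12(1-|x|^2)a .
\]
These are conformal fields with conformal factors $\<a,x\>$ and $g$. The field $X$, which was used in \cite{WX}, is tangent. We write
\[
\chi=\<X,\nu\>,\qquad r=\<R,\nu\>,\qquad \sigma=\<a,\nu\>-\kappa g .
\]
Note that $r=0$ on $\p\Sigma$. Formula \eqref{div} gives the Minkowski-type formulas
\begin{equation}\label{mink}
\int_\Sigma\<a,x\>=\int_\Sigma\kappa\chi,\qquad n\int_\Sigma g=n\int_\Sigma\kappa r+\int_{\p\Sigma}g .
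\end{equation}
The next proposition is their linearization. It contains no integral over $\Gamma$, which reflects the fact that conformal fields preserve angles.

\begin{prop}\label{jac}
For every tangent $Y$ with normal component $f$,
\begin{equation}\label{QX}
Q(X,Y)=n\int_\Sigma(\sigma+\kappa b-X\kappa)f .
\end{equation}
For every admissible $f$,
\begin{equation}\label{QR}
Q(r,f)=n\int_\Sigma(\sigma-R\kappa)f+\int_{\p\Sigma}\big(h(\mu,\mu)g-\<a,\nu\>\big)f .
\end{equation}
\end{prop}

\begin{proof}
Put $\varphi=\<a,x\>$. At every partition, stationary or not,
\[
\delta\mathcal F(X)=n\int_\Sigma\varphi-n\sum_i\int_{\Omega_i}\big((n+1)p_i\varphi+Xp_i\big).
\]
By \eqref{div}, the derivative of $\int_\Sigma\varphi$ along $Y$ is
\[
\int_\Sigma\big(\div_\Sigma(\varphi Y)+f\p_\nu\varphi\big)=\int_\Sigma(n\kappa\varphi+\p_\nu\varphi)f .
\]
Hence $Q(X,Y)=n\int_\Sigma(\p_\nu\varphi-\kappa\varphi-X\kappa)f$, which is \eqref{QX}.

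If $Y$ has compact support in $B\setminus S$, the same computation applies to $R$, cut off away from that support. This proves \eqref{QR} when $f$ vanishes near $\p B$. In general, integration by parts in \eqref{Q} adds the term $\int_{\p\Sigma}(\p_\mu r-r)f$. Since $r=gu+\frac12(1-|x|^2)\<a,\nu\>$, and since $u=0$ and $\mu=x$ on $\p\Sigma$, we have $\p_\mu r=h(\mu,\mu)g-\<a,\nu\>$ there.
\end{proof}

\begin{prop}\label{ids}
For $z\in\rr^q$ and $a,a'\in\rr^{n+1}$,
\begin{gather}
\int_{\p\Sigma}z\<a,\nu\>=n\int_\Sigma z\<a,\nu\>,\label{id1}\\
\int_{\p\Sigma}z\big(\<a,\nu\>\<a',x\>-\<a',\nu\>\<a,x\>\big)=0,\label{id2}\\
\Big|\int_\Sigma\Big(u+\frac\kappa2(1-|x|^2)\Big)\<a,\nu\>\Big|\le C(n)A\,\omega|a| .\label{id3}
\end{gather}
\end{prop}

\begin{proof}
Let $D_i$ be the part of $\p B$ adjacent to $\Omega_i$. If $Y$ is tangent to $\p B$, the divergence theorem with cutoffs gives
\[
\int_{\p\Sigma}z\<Y,\nu\>=\sum_iz_i\int_{D_i}\div_{\p B}Y .
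\]
A rotation field yields \eqref{id2}. For $Y=a-\<a,x\>x$ the right side is $-n\sum z_i\int_{D_i}\<a,x\>$. This equals $n\int_\Sigma z\<a,\nu\>$, because the flux of $a$ out of each cell vanishes. So \eqref{id1} holds.

Next, \eqref{div} for $Y=\frac12(1-|x|^2)a$ reads
\[
\int_\Sigma u\<a,\nu\>=\int_\Sigma\<a,x\>+n\int_\Sigma\kappa\<Y,\nu\>.
\]
By \eqref{mink}, the integral in \eqref{id3} therefore equals $\int_\Sigma\kappa\<X+(n+1)Y,\nu\>$. The field $X+(n+1)Y$ is tangent and divergence free, so the constant part $k$ of $\kappa$ contributes nothing.
\end{proof}

We now pass to vector values. Let $\psi=(a,b)$, where $a=(a^1,\dots,a^d)\in(\rr^{n+1})^d$ and $b\in\rr^d$. Then $g,\chi,r,\sigma$ take values in $\rr^d$. We write the inner product of $\rr^d$ with a dot, and extend $Q$ by summing over the $d$ components. Define
\begin{equation}\label{test}
f_\psi=\gamma g+r-\chi=\gamma g+\<a,\nu\>+ub,\qquad \Theta_\psi=\<a,\nu-kx\>+(\gamma-k)b .
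\end{equation}

\begin{prop}\label{key}
For each $\psi$ there is a sequence $Y_m$ of $d$-tuples of tangent fields such that $\<Y_m,\nu\>\to f_\psi$ in $L^2(\Sigma)$, $\delta V(Y_m)=\delta V(f_\psi)$, and
\[
\limsup_m Q(Y_m,Y_m)\le-\int_\Sigma|\mathring h|^2|g|^2-n\int_\Sigma|\Theta_\psi|^2+C\omega|\psi|^2 .
\]
The constant $C$ depends only on $n$, $q$ and upper bounds for $A$ and $|k|$.
\end{prop}

\begin{proof}
Take cutoffs $\eta,\eta'\to1$ with $\eta'=1$ near the support of $\eta$. The field $\eta\gamma g+\eta'r$ is admissible. Extend it to a tangent field and subtract $X$. For the resulting $Y$ we have $Q(Y,Y)=I_1+I_2+I_3$, where
\begin{align*}
I_1&=Q(X,X)-2Q(\chi,\eta'r)+Q(\eta'r,\eta'r),\\
I_2&=2Q(r,\eta\gamma g)-2Q(\chi,\eta\gamma g),\\
I_3&=Q(\eta\gamma g,\eta\gamma g).
\end{align*}
Below, $\approx$ and $\lesssim$ refer to limits and upper limits as the cutoffs tend to $1$, up to errors bounded by $C\omega|\psi|^2$.

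We have $Q(\eta'r,\eta'r)=Q(r,\eta'^2r)+\int_\Sigma|r|^2|\nabla\eta'|^2$, and $r$ vanishes on $\p\Sigma$. So Proposition \ref{jac} gives
\begin{align*}
I_1&\approx n\int_\Sigma(\sigma+\kappa b)\cdot(\chi-2r)+n\int_\Sigma\sigma\cdot r\\
&=-n\int_\Sigma(\sigma+\kappa b)\cdot(\<a,\nu\>+ub)-n\int_\Sigma\kappa\,b\cdot r .
\end{align*}

In $I_3$, the function $|\eta\gamma g|=\eta|g|$ is the same on all interfaces. Hence the integral over $\Gamma$ vanishes by \eqref{rhosum}. Applying \eqref{div} to $\sum_sg^sa^s$ gives
\[
\int_\Sigma|\nabla g|^2=n\int_\Sigma\kappa\,g\cdot\<a,\nu\>+\int_{\p\Sigma}g\cdot(g-b).
\]
Since $|h|^2=|\mathring h|^2+n\kappa^2$, Fatou's lemma yields
\[
I_3\lesssim-\int_\Sigma|\mathring h|^2|g|^2+n\int_\Sigma\kappa\,g\cdot\sigma-\int_{\p\Sigma}b\cdot g .
\]
We add these two results and use $\kappa g=\<a,\nu\>-\sigma$. This gives
\[
I_1+I_3\lesssim-\int_\Sigma|\mathring h|^2|g|^2-n\int_\Sigma|\sigma|^2-b\cdot T,
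\]
where
\[
T=n\int_\Sigma\big[\kappa\<a,\nu\>+(\<a,\nu\>-\kappa\<a,x\>)u+\kappa r\big]+\int_{\p\Sigma}g .
\]
The second formula in \eqref{mink}, and then the first, turn this into
\begin{align*}
T&=n\int_\Sigma\big[g+\kappa\<a,\nu\>+(\<a,\nu\>-\kappa\<a,x\>)u\big]\\
&=nAb+n\int_\Sigma\Big(u+\frac\kappa2(1-|x|^2)\Big)\<a,\nu\>.
\end{align*}
By \eqref{id3}, $b\cdot T\approx nA|b|^2$.

In $I_2$ the curvature term from \eqref{QR} drops out, because $g\cdot\gamma g=0$. Thus
\[
I_2\approx-2n\int_\Sigma\kappa\,b\cdot\gamma g-2\int_{\p\Sigma}\<a,\nu\>\cdot\gamma g .
\]
The matrix $\gamma$ is skew-symmetric, and each of its entries is a field of the form $z_i-z_j$. So $\int_{\p\Sigma}\<a,\nu\>\cdot\gamma\<a,x\>=0$ by \eqref{id2}, and $\int_{\p\Sigma}\<a,\nu\>\cdot\gamma b=n\int_\Sigma\<a,\nu\>\cdot\gamma b$ by \eqref{id1}. It follows that $I_2\approx-2n\int_\Sigma\sigma\cdot\gamma b$. Since $|\gamma b|=|b|$, we conclude that
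\[
Q(Y,Y)\lesssim-\int_\Sigma|\mathring h|^2|g|^2-n\int_\Sigma|\sigma+\gamma b|^2 .
\]
Moreover, $\sigma+\gamma b=\Theta_\psi+O(\omega|\psi|)$.

Finally, $\<Y,\nu\>\to f_\psi$ in $L^2$. We make the first variation of the volumes exactly equal to $\delta V(f_\psi)$ by adding small multiples of finitely many fixed fields supported near points of type (a). The cutoffs are eventually equal to $1$ on their supports, so the upper limit is unchanged.
\end{proof}

\subsection{Rigidity for stable partitions}

From now on $q\le n+2$. Put
\[
\NN(\Omega)=\{\psi:\Theta_\psi=0\text{ on all interfaces}\}.
\]
The parameter $\psi$ ranges over a space of dimension $d(n+2)$, and $\delta V(f_\psi)$ lies in $E^d$. Hence
\begin{equation}\label{count}
\dim\{\psi:\delta V(f_\psi)=0\}\ge d(n+3-q)>0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{stable}]
Here $\omega=0$. If $\delta V(f_\psi)=0$, then stability and Proposition \ref{key} give $|\mathring h|\,|g|=0$ and $\psi\in\NN(\Omega)$. By \eqref{count} there is such a $\psi\ne0$, and some component of $g$ is then a nonzero affine function. Off its zero set we have $\mathring h=0$. An open piece of an interface inside its zero set is flat. By continuity $\mathring h=0$ everywhere.
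\end{proof}

For a stable partition, the quantities $c$ and $\zeta$ in \eqref{czeta} are therefore locally constant fields. The \emph{rank} of $\Omega$ is the dimension of the span of the values of $c$. Let $W\subset\rr^{n+1}$ be the orthogonal complement of that span.

\begin{prop}\label{rank}
A stable partition has rank at most $q-1$.
\begin{itemize}
\item[(i)] If the rank is at most $q-2$, then $\NN(\Omega)=\{(a,0):a\in W^d\}$.
\item[(ii)] If the rank is $q-1$, there are an injective linear map $C:E\to\rr^{n+1}$ and a vector $\zeta\in E$ such that each $\Sigma_{ij}$ lies in the oriented sphere $(Ce_{ij},k_i-k_j,\zeta_i-\zeta_j)$. The space $\NN(\Omega)$ has dimension $d(n+3-q)$ and is given by
\begin{equation}\label{null}
\<a,Cy\>=(\<k,y\>-\gamma(y))b\qquad\text{for all }y\in E .
\end{equation}
\item[(iii)] If in {\rm(ii)} we have $C^TC=G_k$ and $\zeta=0$, then $\Omega$ is standard.
\end{itemize}
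\end{prop}

\begin{proof}
The elements of $\NN(\Omega)$ with $b=0$ form $W^d$. By the preceding proof and \eqref{count},
\[
d(n+3-q)\le\dim\NN(\Omega)\le d(\dim W+1).
\]
So the rank is at most $q-1$. If it equals $q-1$, then some $\psi\in\NN(\Omega)$ has $b\ne0$.

Conversely, let $\psi\in\NN(\Omega)$ have $b\ne0$. The map $y\mapsto(\<k,y\>-\gamma(y))b$ is injective on $E$ by \eqref{cliff}. On $\Sigma_{ij}$, the vector $\<a,c\>$ is the value of this map at $e_{ij}$. The vectors $e_{ij}$ of the nonempty interfaces span $E$, so the rank is at least $q-1$. This proves (i). When the rank is $q-1$, the map $\<a,\cdot\>$ must be injective on the span of $c$. Hence $c=Ce_{ij}$ on $\Sigma_{ij}$ for an injective linear map $C$. The description of $\NN(\Omega)$ and its dimension follow.

To treat $\zeta$, we first show that the cells are connected when the rank is $q-1$. Otherwise, split one cell into two disjoint nonempty open sets. This gives a regular stationary partition with $q+1$ cells and with the same $\Sigma$ and $Q$. Apply Proposition \ref{key} to it, with $d'=2^{q+1}$ in place of $d$. The parameters $\psi$ which preserve the original $q$ volumes form a space of dimension at least $d'(n+3-q)$, and they satisfy $\Theta_\psi=0$ by stability. If one of them has $b\ne0$, the previous paragraph gives rank at least $q$. If none has, then $\dim W\ge n+3-q$ and the rank is at most $q-2$. Both are impossible.

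The locally constant field $\zeta$ adds up to zero at each triple junction. The set $B\setminus S$ is connected and simply connected, because $S$ is closed and $\HH^{n-1}(S)=0$. Summing $\zeta$ over the crossings of a generic path therefore defines a locally constant function on $B\setminus\Sigma$ whose jumps are $\zeta$. This function is constant on each cell, which completes (ii).

For (iii), use the Klein coordinate $y=2x/(1+|x|^2)$, which ranges over the unit ball. Let $w$ be the function equal to $\<c_i,y\>+k_i$ on the image of $\Omega_i$. It is of bounded variation and does not jump across the interfaces. Across $\Sigma_{ij}$ its gradient jumps by $c_j-c_i$ in the direction of $c_i-c_j$. So its distributional Hessian is nonpositive, and $w$ is concave. Each function $\<c_j,y\>+k_j$ agrees with $w$ on an open set, and hence lies above $w$ everywhere. Thus $\Omega=\Omega(C,k)$.
\end{proof}

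\section{Least-area partitions of a ball}\label{sec5}

Fix the volumes, and let $\MM$ be the set of minimizers of $A$. By compactness and lower semicontinuity, $\MM$ is nonempty and compact in $L^1$. Its elements are stable, so they have spherical interfaces. By Proposition \ref{conv}, their pressures are bounded.

\subsection{A maximum principle on the set of minimizers}

We first compute how $f_\psi$ moves the spheres.

\begin{lemma}\label{vel}
Let $\Omega\in\MM$ and $\psi\in\NN(\Omega)$. On a piece of interface lying in the sphere $(c,k,\zeta)$, we have $f_\psi=-\dot\ell$, where $\dot\ell$ is the $d$-tuple of tangent vectors to $\mathcal S$ given by
\begin{equation}\label{dots}
\dot c=b\otimes c-(k+\gamma)a,\qquad \dot k=0,\qquad \dot\zeta=2\zeta b .
\end{equation}
\end{lemma}

\begin{proof}
We have $\<a,c\>=(k-\gamma)b$ and $\nu=c+kx$. Hence $f_\psi=(k+\gamma)\<a,x\>+(k+u)b$. On the sphere,
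\[
k+u=\<c,x\>+k(1+|x|^2)=2\zeta-\<c,x\>.
\]
This gives \eqref{dots}. By \eqref{cliff}, $\<\dot c,c\>+k\dot\zeta=(|c|^2-k^2-1+2k\zeta)b=0$, so $\dot\ell$ is tangent to $\mathcal S$.
\end{proof}

Fix $\Omega^0\in\MM$ and distinct points $x_t\in\Sigma_{i_tj_t}$ of type (a), for $t=1,\dots,N$. By Proposition \ref{conv}, there are small disjoint balls $U_t$ around these points with the following property. Every $\Omega\in\MM$ near $\Omega^0$ satisfies $\Omega_{i_t}\cap U_t=\{\ell_t<0\}\cap U_t$ and $\Omega_{j_t}\cap U_t=\{\ell_t>0\}\cap U_t$ for some $\ell_t\in\mathcal S$. The resulting point
\[
\ell(\Omega)=(\ell_1,\dots,\ell_N)\in\mathcal S^N\subset\rr^{(n+3)N}
\]
depends continuously on $\Omega$. For $\psi\in\NN(\Omega)$, let $\dot\ell^1,\dots,\dot\ell^d\in\rr^{(n+3)N}$ be the velocities given by \eqref{dots}.

\begin{prop}\label{mp}
Let $\mathcal U$ be a small neighborhood of $\Omega^0$ in $\MM$. Let $\Phi$ be a smooth function near $\ell^0=\ell(\Omega^0)$ such that $\Phi(\ell(\Omega))\le\Phi(\ell^0)$ for all $\Omega\in\mathcal U$. Then there are $\Omega\in\mathcal U$ with $\ell(\Omega)=\ell^0$, and a subspace $\NN'\subset\NN(\Omega)$ of dimension $d(n+3-q)$, such that
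\[
\sum_{s=1}^d\nabla^2\Phi(\ell^0)(\dot\ell^s,\dot\ell^s)\le C\,|\nabla\Phi(\ell^0)|\,|\psi|^2\qquad\text{for all }\psi\in\NN'.
\]
The constant $C$ does not depend on $\Phi$.
\end{prop}

\begin{proof}
We first express $\ell$ through moments. For $\varphi\in C_c^\infty(U_t)$, the function $\ell_t\mapsto\int_{\{\ell_t<0\}}\varphi$ is smooth near $\ell_t^0$, with differential $-\int_{\{\ell_t=0\}}\varphi\,\dot\ell_t$. A nonzero tangent vector $\dot\ell_t$ does not vanish identically on the sphere inside $U_t$. So finitely many such functions give an immersion of $\mathcal S$ near $\ell_t^0$. Taking a local left inverse, we get a finite family of moments $\mm'$ and a smooth map $\mathcal R$ with
\[
\mathcal R(\mm'(\Omega))=\ell(\Omega)\qquad\text{for }\Omega\in\MM\text{ near }\Omega^0 .
\]
By Lemma \ref{vel}, $d\mathcal R$ sends $\delta\mm'(f_\psi^s)$ to $\dot\ell^s$ for $\psi\in\NN(\Omega)$.

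Add one more moment $m_0=\sum_i\int_{\Omega_i}\varphi_i$, with $\varphi_i$ close in $L^1$ to the characteristic function of $\Omega_i^0$. Then $m_0(\Omega^0)-m_0(\Omega)$ is uniformly close to $\frac12\sum_i|\Omega_i\triangle\Omega_i^0|$. Let $\mm=(m_0,\mm')$ and $\mm^0=\mm(\Omega^0)$. With a good enough choice of the $\varphi_i$, every $\Omega\in\MM$ whose moments are near $\mm^0$ lies in $\mathcal U$ and satisfies $\mathcal R(\mm'(\Omega))=\ell(\Omega)$. Let $\theta\ge0$ be a smooth function which equals $1$ near $\mm^0$ and has small support, and set
\[
\Psi(\mm)=\theta(\mm)\big(\Phi(\mathcal R(\mm'))-\Phi(\ell^0)\big)-|\mm-\mm^0|^4 .
\]
Then $\Psi\le-|\mm-\mm^0|^4$ on $\MM$, and $\Psi(\mm^0)=0$.

For $\ep>0$, let $\Omega^\ep$ minimize $A-\ep\Psi(\mm)$ with the given volumes, and write $\mm^\ep=\mm(\Omega^\ep)$. Comparison with $\Omega^0$ gives
\[
0\le A(\Omega^\ep)-A(\Omega^0)\le\ep\Psi(\mm^\ep).
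\]
So along a sequence $\ep\to0$, the partitions $\Omega^\ep$ converge with their areas to some $\Omega\in\MM$ with $\Psi(\mm(\Omega))\ge0$. Hence $\mm(\Omega)=\mm^0$, and therefore $\Omega\in\mathcal U$ and $\ell(\Omega)=\ell^0$. By Theorem \ref{regthm}, $\Omega^\ep$ is regular and stationary, with
\[
\omega^\ep\le C\ep\,\big(|\nabla\Phi(\ell^0)|+o(1)\big).
\]
Its constants $k^\ep$ converge by Proposition \ref{conv}.

By \eqref{count} we may choose a subspace $\NN^\ep$ of dimension $d(n+3-q)$ on which $\delta V(f_\psi)=0$ for the partition $\Omega^\ep$. Theorem \ref{regthm} and Proposition \ref{key} give, for $\psi\in\NN^\ep$,
\begin{equation}\label{pen}
n\int_{\Sigma^\ep}|\Theta_\psi|^2+\ep\sum_s\nabla^2\Psi(\mm^\ep)\big(\delta\mm(f_\psi^s),\delta\mm(f_\psi^s)\big)\le C\omega^\ep|\psi|^2 .
\end{equation}
After passing to a subsequence, $\NN^\ep$ converges to a subspace $\NN'$. All the integrals in \eqref{pen} converge by Proposition \ref{conv}. Letting $\ep\to0$ shows that $\NN'\subset\NN(\Omega)$. Dropping the first term, dividing by $\ep$ and letting $\ep\to0$ shows that
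\[
\sum_s\nabla^2(\Phi\circ\mathcal R)\big(\delta\mm'(f_\psi^s),\delta\mm'(f_\psi^s)\big)\le C|\nabla\Phi(\ell^0)||\psi|^2\qquad(\psi\in\NN').
\]
By the chain rule, the left side differs from $\sum_s\nabla^2\Phi(\dot\ell^s,\dot\ell^s)$ by at most $C|\nabla\Phi(\ell^0)||\psi|^2$.
\end{proof}

\subsection{Rigidity for least-area partitions}

We say that points $x_1,\dots,x_{q-1}$ as above \emph{form a tree} if the vectors $e_{i_tj_t}$ are a basis of $E$. Such points exist for every minimizer. For a minimizer of rank $q-1$, the data $(C,k,\zeta)$ of Proposition \ref{rank} are linear functions of $\ell_1,\dots,\ell_{q-1}$.

\begin{lemma}\label{clopen}
The standard partitions in $\MM$ form an open and closed subset of $\MM$.
\end{lemma}

\begin{proof}
By Lemma \ref{std} they form at most one orbit of $O(n+1)$, which is closed. Let $\Omega\in\MM$ be near a standard one. By Proposition \ref{conv}, it has rank $q-1$ and each $\Sigma_{ij}$ reaches $\p B$. Since $\zeta$ vanishes on $\p\Sigma$ by \eqref{czeta}, we get $\zeta=0$. The equation of $\mathcal S$ then gives $|Ce_{ij}|^2=1+(k_i-k_j)^2$ for all $i\ne j$. This means $C^TC=G_k$, and Proposition \ref{rank}(iii) applies.
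\end{proof}

\begin{prop}\label{full}
Every minimizer of rank $q-1$ is standard.
\end{prop}

\begin{proof}
For such a minimizer put $G=C^TC$. Let $\lambda_1,\dots,\lambda_{q-1}>0$ be the eigenvalues of $G_k^{-1}G$, and define
\[
L={\rm tr}(G_k^{-1}G)-\log\det(G_k^{-1}G)+|\zeta|^2=\sum_j(\lambda_j-\log\lambda_j)+|\zeta|^2 .
\]
Suppose that there are nonstandard minimizers of rank $q-1$, and take a sequence of them along which $L$ tends to its infimum. A subsequence converges to some $\Omega^0\in\MM$, which is nonstandard by Lemma \ref{clopen}. Choose points forming a tree for $\Omega^0$. Then $(C,k,\zeta)$ converges along the subsequence, and the $\lambda_j$ stay away from zero. So $\Omega^0$ has rank $q-1$ and attains the infimum. All minimizers near $\Omega^0$ are nonstandard and of rank $q-1$. Thus $L$, regarded as a smooth function of $\ell$, has a local minimum on $\MM$ at $\Omega^0$.

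Fix a solution $\psi$ of \eqref{null} with $b\ne0$. By \eqref{dots} and linearity,
\[
\dot Cy=b\otimes Cy-(\<k,y\>+\gamma(y))a .
\]
Using \eqref{null} and \eqref{cliff}, we obtain
\[
\<\dot Cy,Cy\>=\big(|Cy|^2-\<k,y\>^2-\tfrac12|y|^2\big)b .
\]
So in the direction $\dot\ell^s$ we have $\dot G=2b^s(G-G_k)$, $\dot k=0$ and $\dot\zeta=2b^s\zeta$. Consequently
\[
dL(\dot\ell^s)=2b^sD,\qquad\text{where}\quad D=\sum_j\frac{(\lambda_j-1)^2}{\lambda_j}+2|\zeta|^2 .
\]
By Proposition \ref{rank}(iii), $D>0$ at $\Omega^0$.

Apply Proposition \ref{mp} to $\Phi=\exp(-\Lambda(L-L(\ell^0)))$ with $\Lambda>0$. The minimizer $\Omega$ that it provides has the same $(C,k,\zeta)$ as $\Omega^0$. By Proposition \ref{rank}(ii), $\NN'$ is the whole solution space of \eqref{null}, so it contains our $\psi$. Hence
\[
4\Lambda^2|b|^2D^2-\Lambda\sum_s\nabla^2L(\dot\ell^s,\dot\ell^s)\le C\Lambda|\nabla L|\,|\psi|^2 ,
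\]
where only $\Lambda$ varies. This fails for large $\Lambda$.
\end{proof}

\begin{prop}\label{low}
No minimizer has rank less than $q-1$.
\end{prop}

\begin{proof}
Otherwise, let $\rho\le q-2$ be the largest such rank, and let it be attained by $\Omega^0$. By Lemma \ref{clopen} and Proposition \ref{full}, all minimizers near $\Omega^0$ have rank at most $\rho$. Choose points $x_1,\dots,x_N$ such that the first $q-1$ form a tree and such that the matrix $M=(c_1,\dots,c_N)$ has rank $\rho$ at $\Omega^0$. Here $c_t$ is the first entry of $\ell_t$. Then $M$ has rank exactly $\rho$ at all nearby minimizers.

The matrices of rank $\rho$ form a smooth manifold. Its tangent space at $M$ consists of the matrices which map $\ker M$ into ${\rm im}\,M$. Let $\Phi$ be the squared distance from $M$ to this manifold. Then $\Phi$ vanishes on nearby minimizers, and $\nabla\Phi(\ell^0)=0$. Proposition \ref{mp} gives a nearby minimizer $\Omega$ and a nonzero $\psi\in\NN(\Omega)$ for which $\sum_s\nabla^2\Phi(\dot\ell^s,\dot\ell^s)\le0$. Thus each velocity $\dot M^s$ is tangent to the manifold.

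The rank of $\Omega$ is $\rho$, so $W=({\rm im}\,M)^\perp$. By Proposition \ref{rank}(i), $\psi=(a,0)$ with $0\ne a\in W^d$. Since $\rho\le q-2$, there is a nontrivial relation $\sum_{t\le q-1}\tau_tc_t=0$. The vector $y=\sum_{t\le q-1}\tau_te_{i_tj_t}$ is nonzero, because the points form a tree. By \eqref{dots},
\[
\sum_{t\le q-1}\tau_t\dot c_t=-(\<k,y\>+\gamma(y))a .
\]
The right side lies in $W^d$, and it is nonzero by \eqref{cliff}. So some $\dot M^s$ sends an element of $\ker M$ outside ${\rm im}\,M$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The set $\MM$ is nonempty, and by Propositions \ref{full} and \ref{low} all its elements are standard. By Lemma \ref{std}, any standard partition with the given volumes differs from one of them by an orthogonal transformation.
\end{proof}

\appendix
\section{Proof of the regularity statements}\label{app}

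We use the following theorem of Colombo--Edelen--Spolaor, which builds on work of Allard, Taylor, Simon and Naber--Valtorta. See \cite[Theorem 1.3 and Section 3.1]{CES}, and also \cite[Section 2.6]{MN2}.

\begin{theorem}[\cite{CES}]\label{ces}
Consider a multiplicity-one integral $n$-varifold in an open subset of $\rr^{n+1}$, with bounded mean curvature and no boundary. Suppose that it is carried by a union of integral cycles, and that its support $M$ is $(\mathbf M,Cs,\delta)$-minimizing in Almgren's sense. Then $M=M_n\cup M_{n-1}\cup M_{n-2}\cup M_{n-3}$. Near points of the first three sets, $M$ is $C^{1,\alpha}$-equivalent to a hyperplane, to $\mathbf Y\times\rr^{n-1}$ and to $\mathbf T\times\rr^{n-2}$, respectively, where $\mathbf Y$ is the triple junction and $\mathbf T$ is the tetrahedral cone. The set $M_{n-3}$ is relatively closed and has locally finite $\HH^{n-3}$ measure.
\end{theorem}

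\begin{proof}[Proof of Theorem \ref{regthm}]
There are fields $Z_1,\dots,Z_{q-1}$ with compact support in $B$ whose first variations of volume span $E$; see \cite[Chapter 29]{Ma}. Consider the finite-dimensional family obtained by composing their flows with the flow of a tangent field $Y$. The first and second order Lagrange conditions on this family give stationarity and the inequality for $Q$.

The functional $\Psi(\mm)$ is Lipschitz in $L^1$. So Almgren's volume-fixing lemma \cite[Chapter 29]{Ma} gives
\[
A(\Omega)\le A(\Omega')+C\sum_i|\Omega_i\triangle\Omega_i'|
\]
whenever $\Omega'$ differs from $\Omega$ only in a sufficiently small ball, which may cross $\p B$.

We now reflect, in the manner of Gr\"uter--Jost \cite{GJ}. Let $\iota(x)=x/|x|^2$, and let $\tilde\Omega_i=\Omega_i\cup\iota(\Omega_i)$, considered in $B_2(0)$. The interfaces of $\tilde\Omega$ have no area on $\p B$. The map $\iota$ is an isometry of the Lipschitz metric $\beta^2|dx|^2$, where $\beta=\min(1,|x|^{-2})$. A competitor for $\tilde\Omega$ restricts to a competitor for $\Omega$ on each side of $\p B$, so $\tilde\Omega$ satisfies the displayed inequality in this metric. The oscillation of $\beta$ on a ball of radius $s$ is $O(s)$, and the volume term is absorbed by the isoperimetric inequality. Hence the Euclidean areas satisfy
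\[
A(\tilde\Omega;O)\le(1+Cs)A(\tilde\Omega';O)
\]
for every competitor $\tilde\Omega'$ whose difference from $\tilde\Omega$ is compactly contained in an open set $O$ of small diameter $s$. By Almgren's construction of a competitor from a Lipschitz deformation, the closure $\tilde\Sigma$ of the interfaces is $(\mathbf M,Cs,\delta)$-minimizing; see \cite{LM}.

In the metric $\beta^2|dx|^2$, the first variation of $\tilde\Sigma$ along a field equals the first variation along its $\iota$-invariant part. That part is tangent to $\p B$. So stationarity shows that $\tilde\Sigma$ has bounded mean curvature and no boundary in this metric. The same holds in the Euclidean metric, since $\beta$ is Lipschitz. The monotonicity formula now gives the area bound in Definition \ref{reg}. The boundaries of the cells are cycles, so Theorem \ref{ces} applies to $\tilde\Sigma$.

The inversion preserves each cell. Therefore $M_n$ meets $\p B$ orthogonally, and so does the junction $M_{n-1}$. In particular, $M_{n-1}\cap\p B$ is a $C^1$ manifold of dimension $n-2$. Put
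\[
S=\bar B\cap\big(M_{n-2}\cup M_{n-3}\cup(M_{n-1}\cap\p B)\big).
\]
This compact set is a countable union of compact sets of finite $\HH^{n-2}$ measure. Away from $S$, each sheet in $\bar B$ is of class $C^{1,\alpha}$, and its mean curvature is the restriction of a smooth ambient function. It is smooth in the interior and up to $\p B$ by Schauder theory for the Neumann problem. It is smooth up to $\Gamma$ by the theorem of Kinderlehrer--Nirenberg--Spruck \cite{KNS}, applied as in \cite[Section 5]{MN0}. Thus $\Omega$ is regular.
\end{proof}

\begin{proof}[Proof of Proposition \ref{conv}]
The $\rr^q$-valued functions $\sum_ie_i1_{\Omega_i^m}$ converge strictly in $BV(B)$. Reshetnyak's continuity theorem \cite[Theorem 2.39]{AFP} gives (ii). Passing to the limit in the equations $\delta\mathcal F(Z_j)=0$, where the fields $Z_j$ are chosen for $\Omega$ as above, gives (i). The reflected varifolds therefore have uniformly bounded mean curvature and converge to $\tilde\Sigma$. Near a point of type (a) or (c), the limit is a single $C^1$ sheet of multiplicity one. Allard's theorem \cite{Al} gives the convergence of graphs in (iii), and $L^1$ convergence identifies the two adjacent cells.
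\end{proof}

\end{document}
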